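\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{ON THE LYAPUNOV EXPONENTS OF THE ANDERSON MODEL NEAR A MOBILITY EDGE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model on $\Z^d$, $d\ge2$, with an i.i.d.\ potential of bounded density, and with a constant magnetic field allowed when $d=2$. We prove that the quenched and annealed Lyapunov exponents agree up to a subpolynomial factor as they tend to zero. When the density has finite Fisher information, we deduce the Harris bound $\nu\ge 2/d$ for the decay length of the eigenfunctions themselves, at every mobility edge.
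\end{abstract}

\section{Introduction}

Let $V(x)$, $x\in\Z^d$, $d\ge2$, be independent real random variables with a common distribution function $F$. The Anderson model is the operator on $\ell^2(\Z^d)$ given by
\begin{equation}
(H\psi)(x)=V(x)\psi(x)-\sum_{y\sim x}J(x,y)\psi(y),
\end{equation}
where $y\sim x$ means that $x$ and $y$ are nearest neighbours. We take $J(x,y)=1$. When $d=2$ we also allow a constant magnetic field. In that case $J(y,x)=\overline{J(x,y)}$, $|J(x,y)|=1$, and the product of $J$ around each positively oriented unit square is a fixed number $e^{i\theta}$.

For $K\ge1$, let $\mathcal D_K$ be the set of distribution functions which have a density bounded by $K$ and satisfy $\int|t|^{1/2}dF(t)\le K$. We always assume $F\in\mathcal D_K$, and the energy $E$ lies in $[-K,K]$. Positive constants $c,C$ depend only on $d$ and $K$ and may change from line to line. We write $|x|$ for the $\ell_\infty$-norm and $B_r=\{x\in\Z^d:|x|\le r\}$.

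For $\Lambda\subset\Z^d$ let $H_\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$, and let
\[
G_\Lambda(x,y;z)=\langle\delta_x,(H_\Lambda-z)^{-1}\delta_y\rangle,\qquad G=G_{\Z^d}.
\]
We use this Green function for $\im z>0$ and, when $\Lambda$ is finite, also for real $z$, where it is defined almost surely. The following bound goes back to Aizenman and Molchanov \cite{AM}; see \cite[Chapter 8]{AW}.

\textbf{Theorem A.} For all such $\Lambda$ and $z$, and all $x,y\in\Lambda$,
\[
\EE\big[\,|G_\Lambda(x,y;z)|^{1/2}\ \big|\ V(u),\ u\notin\{x,y\}\big]\le C .
\]

Put $a(x,y,z)=-\ln|G(x,y;z)|$. For $\im z>0$ the quenched and annealed Lyapunov exponents are
\begin{equation}
\alpha_F(z)=\lim_{n\to\infty}\frac1n\,\EE\,a(0,ne_1,z),\qquad
\beta_F(z)=\liminf_{n\to\infty}\Big(-\frac8n\ln\EE|G(0,ne_1;z)|^{1/8}\Big).
\end{equation}
The first limit exists by \eqref{inf} below. The second quantity uses a fractional moment because the first moment is not controlled inside the spectrum. At a real energy we set
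\begin{equation}
\alpha_F(E)=\limsup_{\eta\downarrow0}\alpha_F(E+i\eta),\qquad
\beta_F(E)=\liminf_{\eta\downarrow0}\beta_F(E+i\eta).
\end{equation}
Theorem A and Jensen's inequality give $0\le\beta_F\le\alpha_F$. In the language of physics, $1/\alpha_F$ is the typical localization length and $1/\beta_F$ is the average one. A \emph{mobility edge} is a boundary point of the set of energies where $\alpha_F=0$.

A third length comes from finite volumes. Define
\begin{equation}
\Phi_\ell(u,z)=\sum_{(b,b')}|G_{u+B_\ell}(u,b;z)|,
\end{equation}
where the sum is over the edges with $b\in u+B_\ell$ and $b'\notin u+B_\ell$. We call an integer $\ell\ge\ell_0$ a \emph{localizing scale} if
\begin{equation}\label{crit}
\PP\Big(\max_{u\in B_\ell}\Phi_\ell(u,E)>1/\ell\Big)\le\delta .
\end{equation}
The constants $\delta$ and $\ell_0$ depend only on $d$ and $K$ and are chosen in Section 3. Let $N=N_F(E)$ be the smallest localizing scale, with $N=\infty$ if there is none.

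Below the spectrum these exponents belong to the theory of random walks in random potentials. Indeed, if $J=1$ and $V=2d\,e^{U}$ with $U\ge0$, then $G(0,x;0)/G(x,x;0)$ is the probability that a simple random walk, killed at rate $U$, reaches $x$. In that setting the quenched and annealed exponents were constructed by Zerner \cite{Zer} and Flury \cite{Flu}, and compared at weak disorder in \cite{Zyg,KMZ}. Le \cite{Le} proved that both are continuous in the law of the potential. We study the same two questions, comparison and continuity, inside the spectrum and at the points where the exponents vanish.

The expected modulus of continuity is given by the Harris criterion \cite{Har}: if the localization length diverges like $|E-E_c|^{-\nu}$, then $\nu\ge2/d$. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved this inequality for lengths defined by finite-volume events, as $N$ is. Multiscale analysis \cite{DK,GK} and the criteria of \cite{ASFH} show that eigenfunctions decay \emph{at least} at the rate suggested by such a length. To transfer the Harris bound to the eigenfunctions one needs the opposite inequality, namely that they do not decay much faster.

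The opposite inequality fails in some disordered systems. In the random transverse-field Ising chain, the average correlation length has exponent $2=2/d$ and the typical one has exponent $1$ \cite{Fis}. It has been argued that intrinsic exponents may violate the bound more generally \cite{PSZ}, and two different critical lengths are reported for the Anderson model on random graphs \cite{GM}. Lower bounds on eigenfunctions are delicate even on a strip \cite{GS}.

We show that on $\Z^d$ the three lengths have the same critical exponent. Write
\[
\Theta(t)=\exp\big(C\sqrt{\ln(2+t)}\,\big),
\]
where $C$ may again change from line to line. This function grows more slowly than any power of $t$.

\begin{theorem}\label{thm1}
If $N_F(E)=\infty$, then $\alpha_F(E)=\beta_F(E)=0$. If $N=N_F(E)<\infty$, then
\begin{equation}\label{main}
\frac1{N\,\Theta(N)}\le\beta_F(E)\le\alpha_F(E)\le\frac{\Theta(N)}N .
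\end{equation}
In particular $\alpha_F(E)\le\beta_F(E)\,\Theta(1/\beta_F(E))$ whenever $\beta_F(E)>0$.
\end{theorem}

The Hellinger distance $\rho$ between two laws with densities $f$ and $g$ is defined by $\rho^2=1-\int\sqrt{fg}$.

\begin{theorem}\label{thm2}
Let $F,F_c\in\mathcal D_K$ and $E,E_c\in[-K,K]$, and assume $\alpha_{F_c}(E_c)=0$. Let $\rho>0$ be the Hellinger distance between the laws $F(\cdot+E)$ and $F_c(\cdot+E_c)$. Then
\[
\alpha_F(E)\le\rho^{2/d}\,\Theta(1/\rho).
\]
\end{theorem}

The decay rate of a function $\psi\in\ell^2(\Z^d)$ is
\[
m(\psi)=\liminf_{|x|\to\infty}\frac{-\ln|\psi(x)|}{|x|}.
\]

\begin{theorem}\label{thm3}
Almost surely, every eigenfunction $\psi$ of $H$ with eigenvalue $E\in[-K,K]$ satisfies
\[
\frac{\alpha_F(E)}{\Theta(1/\alpha_F(E))}\le m(\psi)\le\alpha_F(E),
\]
where the left side is read as $0$ if $\alpha_F(E)=0$.
\end{theorem}

If the density $f$ of $F$ has finite Fisher information $I=4\int((\sqrt f)')^2$, then a shift by $E-E_c$ has $\rho^2\le I(E-E_c)^2/8$. Theorems \ref{thm2} and \ref{thm3} then give the following.

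\begin{corollary}[Harris bound]\label{cor}
Assume that $F$ has finite Fisher information and $\alpha_F(E_c)=0$. Then, as $E\to E_c$,
\[
\alpha_F(E)\le|E-E_c|^{2/d-o(1)} .
\]
Almost surely, the same bound holds for the decay rate of every eigenfunction with eigenvalue $E$. In particular, if either the typical localization length or the decay length of the eigenfunctions behaves like $|E-E_c|^{-\nu+o(1)}$, then $\nu\ge2/d$.
\end{corollary}

\begin{remark}
Mobility edges are known to exist in the magnetic case. Take $\theta=2\pi/3$ and let $V$ be supported in a short interval. The Hall conductance is zero below the spectrum and non-zero in the first gap. It is constant on any interval of energies where the fractional moments of $G$ decay exponentially \cite{BES,AG}. By Proposition \ref{propFM}, $\alpha_F$ must therefore vanish somewhere in the lowest band. For finite Fisher information, Corollary \ref{cor} gives $\nu\ge1$ at this quantum Hall transition.
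\end{remark}

\begin{remark}
For $d\ge3$, absolutely continuous spectrum at weak uniform disorder is established in the recent preprint \cite{OAI}, which we do not use. Theorems \ref{thm1} and \ref{thm3} apply to the uniform law. Its Fisher information is infinite and $\rho^2$ is of order $|E-E_c|$, so in that case Theorem \ref{thm2} gives only $\nu\ge1/d$. We do not prove that an exponent $\nu$ exists, and we do not treat singular laws. We also do not know whether $\Theta$ can be replaced by a constant.
\end{remark}

The lower bound in \eqref{main} is a quantitative form of the arguments of \cite{DK,GK,ASFH}. The passage from Theorem \ref{thm1} to Theorem \ref{thm2} is the argument of \cite{CCFS}. The main work is the upper bound in \eqref{main}.

For this bound we treat $a(x,y,z)$ as a passage time. In critical first passage percolation, Chayes \cite{Cha} showed that the passage time over distance $n$ is $n^{o(1)}$ in every dimension. The bound $\exp(C\sqrt{\ln n})$ for that model is attributed to Kesten in \cite{DLW}. Our recursion over scales is modelled on this result.

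The difficulty is that $G$ is a sum of terms of different signs. It is monotone neither in the potential nor in the domain, and no path certifies that it is large. However, the resolvent identity provides certificates that it is \emph{small}. When the passage time between two sets is large, we find two disjoint certificates, one around each set. We can then use the following inequality, which needs no monotonicity. It was conjectured by van den Berg and Kesten \cite{BK} and proved by Reimer \cite{Rei}; the version for real variables is in \cite{AGH}.

\textbf{Theorem B.} Let $\Lambda$ be finite, $\PP$ a product probability measure on $\R^\Lambda$, and $\mathcal A\subset\R^\Lambda$ a Borel set. Say that $D\subset\Lambda$ \emph{certifies} $\mathcal A$ at $V$ if every configuration that agrees with $V$ on $D$ belongs to $\mathcal A$. Then the set of $V$ at which two disjoint sets certify $\mathcal A$ has probability at most $\PP(\mathcal A)^2$.

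The outcome is the next theorem, proved in Section 2. It shows that below the scale $N$, and in particular at a mobility edge, the Green function does not decay like any stretched exponential. Theorems \ref{thm1}--\ref{thm3} are proved in Section 3. From now on $A=120d$.

\begin{theorem}\label{thm4}
There is $R_0=R_0(d,K)$ with the following property. If $R$ is an integer with $R_0\le R<N_F(E)$, and $R^{-2A}\le\eta\le R^{-A}$, then
\[
\PP\Big(\max_{x\in B_R}a(0,x,E+i\eta)>\Theta(R)\Big)\le R^{-2}.
\]
\end{theorem}

\section{Proof of Theorem \ref{thm4}}

We omit $z$ from the notation when it is fixed. For sets $X,Y$ we write $a(X,Y)=\min_{x\in X,\,y\in Y}a(x,y)$, and we put $a_\Lambda=-\ln|G_\Lambda|$.

We first recall some standard facts. Let $Q\subset\Lambda$ be finite and $u\in Q$. The resolvent identity gives
\begin{align}
G_\Lambda(u,y)&=G_Q(u,y)+\sum_{(b,b')}G_Q(u,b)J(b,b')G_\Lambda(b',y),&&y\in\Lambda,\label{R1}\\
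G_\Lambda(u,y)&=G_Q(u,y)+\sum_{(b,b')}G_\Lambda(u,b')J(b',b)G_Q(b,y),&&y\in Q.\label{R2}
\end{align}
The sums are over the edges with $b\in Q$ and $b'\in\Lambda\setminus Q$, and $G_Q(u,y)=0$ for $y\notin Q$. If $Q=u+B_\ell$ and $u+B_{\ell+1}\subset\Lambda$, then \eqref{R2} implies
\begin{equation}\label{Phi}
\Phi_\ell(u)\le C\ell^{2d}\Big(1+\max_{Q\times Q}|G_Q|\Big)\max_{v:\,\ell\le|v-u|\le\ell+1}|G_\Lambda(u,v)| .
\end{equation}
For $\eta=\im z\in(0,1]$ and every potential, we have $\|G_\Lambda\|\le1/\eta$ and the Combes--Thomas bound \cite[Chapter 10]{AW}
\begin{equation}\label{CT}
|G_\Lambda(x,y)|\le\frac2\eta\,e^{-c\eta|x-y|}.
\end{equation}

The law of the field $(|G(x,y)|)_{x,y}$ is translation invariant. Let $g$ be a signed permutation of the coordinates. If $J=1$, or if $g$ is a rotation, this law is also invariant under $(x,y)\mapsto(gx,gy)$. In the magnetic case, reflections and transposition both reverse the field, so for a reflection $g$ the law is invariant under $(x,y)\mapsto(-gy,-gx)$. Here we use that two choices of $J$ with the same flux are conjugate by a diagonal unitary matrix. In all cases,
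\begin{equation}\label{sym}
a(w+B_r,\,w+gy+B_r)\ \text{ has the same law as }\ a(B_r,\,y+B_r).
\end{equation}

The first lemma is a triangle inequality with a random error. It rests on the same one-site structure as the decoupling estimates of \cite{AM}.

\begin{lemma}\label{tri}
For $\Lambda$ and $z$ as in Theorem A, $x,u,y\in\Lambda$ and $t>0$,
\[
\PP\big(|G_\Lambda(x,u)G_\Lambda(u,y)|>t\,|G_\Lambda(x,y)|\big)\le8K/t .
\]
\end{lemma}

\begin{proof}
Fix the potential off $u$ and regard $G_\Lambda(x,y)$ as a function $\varphi$ of $v=V(u)$. By the rank-one formula, $\varphi$ is a ratio of two polynomials of degree at most one, and $\varphi'=-G_\Lambda(x,u)G_\Lambda(u,y)$. If $\varphi\equiv0$, the event is empty. Otherwise
\[
|\varphi'/\varphi|\le|v-w_1|^{-1}+|v-w_2|^{-1}
\]
for some $w_1,w_2\in\mathbb C$. This exceeds $t$ only if $|v-w_i|<2/t$ for some $i$.
\end{proof}

\begin{lemma}\label{nb}
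If $\im z>0$, $|z|\le K+1$ and $x\sim y$, then $\PP(a(x,y)>t)\le Ce^{-ct}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ contain $x$, $y$ and a third site $u$, and put $\Lambda'=\Lambda\setminus\{u\}$. The Schur complement formula gives
\[
G_\Lambda(x,y)=G_{\Lambda'}(x,y)+\frac{\kappa}{V(u)-w},\qquad
w=z+\sum_{v,v'\in\Lambda',\ v,v'\sim u}J(u,v)G_{\Lambda'}(v,v')J(v',u),
\]
where $\kappa$ and $w$ do not depend on $V(u)$. If $G_{\Lambda'}(x,y)\ne0$, it follows that
\[
G_\Lambda(x,y)=G_{\Lambda'}(x,y)\,\frac{V(u)-w'}{V(u)-w}
\]
with $w'$ independent of $V(u)$. The bound on the density gives $\EE|V(u)-w'|^{-1/2}\le C$, and Theorem A gives $\EE|V(u)-w|^{1/2}\le C$. Hence $a_\Lambda(x,y)-a_{\Lambda'}(x,y)$ has an exponential upper tail.

Now remove from $\Z^d$, one at a time, the $4d-2$ other neighbours of $x$ and $y$. In the remaining set $\{x,y\}$ is a connected component, and the Green function between $x$ and $y$ has modulus $|(V(x)-z)(V(y)-z)-1|^{-1}$. The logarithm of the inverse of this number also has an exponential upper tail. Adding these finitely many terms proves the lemma.
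\end{proof}

Apply Lemma \ref{tri} along a lattice path and use Lemma \ref{nb}. With Theorem A for the negative part, we get
\begin{equation}\label{L2}
\big(\EE\,a(x,y,z)^2\big)^{1/2}\le C(1+|x-y|),\qquad \im z>0,\ |z|\le K+1 .
\end{equation}
By Theorem A and Lemma \ref{tri}, there is a constant $C_0$ such that $x\mapsto\EE\,a(0,x,z)+C_0$ is non-negative and subadditive for every $z$ with $\im z>0$. Therefore the limit defining $\alpha_F(z)$ exists, and
\begin{equation}\label{inf}
\alpha_F(z)=\inf_{n\ge1}\frac{\EE\,a(0,ne_1,z)+C_0}{n}.
\end{equation}

The triangle inequality also shows that a small change of energy changes every entry of the Green function by a bounded factor, however small the entry is.

\begin{lemma}\label{stab}
Let $\Lambda$ be finite and $t\ge1$. With probability at least $1-8K|\Lambda|^3/t$, for all $x,y\in\Lambda$ and all $z$ with $|z-E|\le1/(3t|\Lambda|)$,
\[
\tfrac12|G_\Lambda(x,y;E)|\le|G_\Lambda(x,y;z)|\le\tfrac32|G_\Lambda(x,y;E)| .
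\]
\end{lemma}

\begin{proof}
Write $\Gamma=G_\Lambda(E)$. By Lemma \ref{tri}, with the stated probability $|\Gamma(x,u)\Gamma(u,y)|\le t|\Gamma(x,y)|$ for all triples. By induction, $|\Gamma^{k+1}(x,y)|\le(t|\Lambda|)^k|\Gamma(x,y)|$. Insert this into the series $G_\Lambda(z)=\sum_{k\ge0}(z-E)^k\Gamma^{k+1}$.
\end{proof}

For the rest of the section, $R$ and $z=E+i\eta$ are as in Theorem \ref{thm4}, and $R$ is large. Put
\[
\Lambda=B_{R^{2A+3}},\qquad p=2d+6,\qquad \varepsilon=R^{-4p},\qquad \sigma=C_2\ln R .
\]
By Lemmas \ref{tri} and \ref{nb} and union bounds, we can choose the constant $C_2$ so that the following statements hold.
\begin{itemize}
\item[(i)] $e^{\sigma}\ge(K+2d+3)|\Lambda|/\eta$.
\item[(ii)] Let $\Omega_1$ be the event that $|V|\le e^\sigma$ on $\Lambda$ and that $a_\Lambda(x,y)\le a_\Lambda(x,u)+a_\Lambda(u,y)+\sigma$ for all $x,u,y\in\Lambda$. Then $\PP(\Omega_1)\ge1-\varepsilon$.
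\item[(iii)] Let $\Omega_2$ be the event that, for all $x,u,y\in B_{R^2}$, we have $a(x,y)\le a(x,u)+a(u,y)+\sigma$, and also $a(x,y)\le\sigma$ whenever $|x-y|\le\ell_0$. Then $\PP(\Omega_2)\ge1-R^{-3}$.
\end{itemize}

The next lemma is the key step. If a passage time is small with some probability $\pi$, then it is at most about $1/\pi$ with very high probability.

\begin{lemma}\label{key}
Let $X,Y\subset B_{5R}$ and $\pi\ge R^{-1/2}$. If $\PP(a(X,Y)\le\sigma)\ge\pi$, then
\[
\PP\big(a(X,Y)>C\sigma^2/\pi\big)\le R^{-p}.
\]
\end{lemma}

\begin{proof}
Let $T=a_\Lambda(X,Y)$, which depends on finitely many variables. We claim that for all $t\ge0$,
\begin{equation}\label{dbl}
\PP(T>2t+7\sigma)\le\PP(T>t)^2+\varepsilon .
\end{equation}
Take $V\in\Omega_1$ with $T>2t+7\sigma$, and define
\[
D_X=\{b\in\Lambda:a_\Lambda(X,b)\le t+3\sigma\},\qquad
D_Y=\{b\in\Lambda:a_\Lambda(b,Y)\le t+3\sigma\}.
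\]
These sets are disjoint, since by (ii) a common point would give $T\le2t+7\sigma$.

We check that $D_X$ certifies $\{T>t\}$. Let $V'$ be any potential equal to $V$ on $D_X$, and let $G'_\Lambda$ be its Green function. For $x\in X$ and $y\in Y$,
\[
G_\Lambda(x,y)-G'_\Lambda(x,y)=\sum_{b\in\Lambda\setminus D_X}G_\Lambda(x,b)\,\big(V'(b)-V(b)\big)\,G'_\Lambda(b,y).
\]
In each term $|G_\Lambda(x,b)|\le e^{-t-3\sigma}$, and $|V(b)G'_\Lambda(b,y)|\le e^\sigma/\eta$. The value $V'(b)$ may be large, but the equation $(H'_\Lambda-z)G'_\Lambda=I$ gives
\[
|V'(b)G'_\Lambda(b,y)|\le1+(|z|+2d)/\eta .
\]
By (i), the sum is at most $e^{-t-\sigma}$ in modulus. Therefore
\[
|G'_\Lambda(x,y)|\le e^{-2t-7\sigma}+e^{-t-\sigma}<e^{-t},
\]
as required. The same argument with the identity $G_\Lambda-G'_\Lambda=G'_\Lambda(V'-V)G_\Lambda$ shows that $D_Y$ certifies $\{T>t\}$. Theorem B now gives \eqref{dbl}.

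By \eqref{R1} and \eqref{CT}, $|G-G_\Lambda|\le e^{-R^2}$ on $X\times Y$ for every potential. Hence $\PP(T>\sigma+1)\le1-\pi$. Put
\[
t_0=\sigma+1,\qquad t_{k+1}=2t_k+7\sigma,\qquad u_k=\PP(T>t_k).
\]
Then $t_k\le9\sigma2^k$, and $u_k$ is non-increasing. As long as $u_k\ge\varepsilon^{1/4}=R^{-p}$, inequality \eqref{dbl} gives
\[
(1+\sqrt\varepsilon)\,u_{k+1}\le\big((1+\sqrt\varepsilon)\,u_k\big)^2 .
\]
Since $(1+\sqrt\varepsilon)u_0\le1-\pi/2$, we obtain $u_k\le\max\{R^{-p},\exp(-\pi2^{k-1})\}$ for all $k$.

Take the least $k$ with $\pi2^{k-1}\ge p\ln R$. Then $u_k\le R^{-p}$ and $t_k\le C\sigma^2/\pi\le R$. On $\{T\le t_k\}$ we have $a(X,Y)\le t_k+1$.
\end{proof}

We now use the assumption $R<N$. Put $M=\lceil\exp\sqrt{\ln R}\,\rceil$.

\begin{lemma}\label{link}
Let $r$ and $\ell$ be integers with $\ell_0\le r\le R$ and $\ell_0\le\ell\le\min\{Mr,R\}$. There is $y=y(r,\ell)\in\Z^d$ with $y_1=|y|$ and $|y_1-\ell|\le3r$ such that, for every $w\in\Z^d$ and every signed permutation $g$,
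\begin{equation}\label{linkeq}
\PP\big(a(w+B_r,\,w+gy+B_r)>C\sigma^2M^{2d}\big)\le R^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
The scale $\ell$ is not localizing. So with probability greater than $\delta$ there is $u\in B_\ell$ with $\Phi_\ell(u,E)>1/\ell$. Apply Lemma \ref{stab}, with $t=R^{4d+1}$, to all the cubes $u+B_\ell$, $u\in B_\ell$. The total exceptional probability is at most $C/R\le\delta/2$. Thus with probability at least $\delta/2$ there is $u\in B_\ell$ with $\Phi_\ell(u,z)>1/(2\ell)$.

For such a $u$, inequality \eqref{Phi} and the bound $\|G_Q\|\le1/\eta$ give a site $v$ with
\[
\ell\le|v-u|\le\ell+1,\qquad |G(u,v)|\ge c\,\eta\,\ell^{-2d-1}\ge e^{-\sigma}.
\]
Cover $B_{2\ell+1}$ by at most $CM^d$ translates of $B_r$. For some pair of them, $x+B_r$ and $x'+B_r$, the probability that there are such sites $u\in x+B_r$ and $v\in x'+B_r$ is at least $\pi=cM^{-2d}$.

The vector $y=x'-x$ satisfies $\big||y|-\ell\big|\le2r+1\le3r$. By \eqref{sym} we may assume $y_1=|y|$. Since $\pi\ge R^{-1/2}$ for large $R$, Lemma \ref{key} applies to $X=B_r$ and $Y=y+B_r$. Another use of \eqref{sym} gives \eqref{linkeq}.
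\end{proof}

\textbf{Proof of Theorem \ref{thm4}.}
Let $r_j=\min\{\ell_0M^j,R\}$, and let $n$ be the first index with $r_n=R$. Then $n\le\sqrt{\ln R}+1$. Put $W=C\sigma^2M^{2d}$, with the constant of \eqref{linkeq}. Let $\Omega_3$ be the event that
\[
a(w+B_r,\,w+gy(r,\ell)+B_r)\le W
\]
for all $r\in\{r_0,\dots,r_{n-1}\}$, all $\ell$ allowed in Lemma \ref{link}, all $g$ and all $w\in B_{R^2}$. There are at most $CR^{2d+2}$ conditions, so $\PP(\Omega_2\cap\Omega_3)\ge1-R^{-2}$. The rest of the proof is deterministic and takes place on this event.

Set $s_j=12dR(n-j)$ and
\[
h_j=\max\big\{a(u,v)^+:\ u\in B_{s_j},\ |v-u|\le r_j\big\}.
\]
All the sites used below lie in $B_{s_0+R}\subset B_{R^2}$. By (iii), $h_0\le\sigma$.

Let $1\le j\le n$ and $r=r_{j-1}$. Take $u\in B_{s_j}$ and $v$ with $|v-u|\le r_j$. We approximate $v-u$ one coordinate at a time. Let $k$ be its $i$-th coordinate. If $|k|<2\ell_0$, we do nothing. Otherwise let $y=y(r,\lfloor|k|/2\rfloor)$. The vectors $y$ and $(y_1,-y_2,\dots,-y_d)$ have sum $2y_1e_1$. Hence two images of $y$ under signed permutations have sum $2y_1\operatorname{sign}(k)e_i$, and $|2y_1-|k||\le7r$.

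In this way we get sites $u=w_0,w_1,\dots,w_l$, with $l\le2d$ and $|w_l-v|\le7r$. Each increment $w_i-w_{i-1}$ is of the form $gy(r,\ell)$. On $\Omega_3$ there are sites
\[
x_i\in w_{i-1}+B_r,\qquad x_i'\in w_i+B_r,\qquad a(x_i,x_i')\le W .
\]
Consider the chain $u,x_1,x_1',\dots,x_l,x_l',v$. The gap from $u$ to $x_1$ has length at most $r$. Each gap from $x_i'$ to $x_{i+1}$ has length at most $2r$, and the last gap has length at most $8r$. Together the gaps can be filled by at most $4d+7$ steps of length at most $r$. All these sites are within distance $12dR$ of $u$, so they lie in $B_{s_{j-1}}$. The triangle inequality in (iii) gives
\[
h_j\le(4d+7)h_{j-1}+2dW+(6d+7)\sigma .
\]
Therefore $h_n\le C(4d+7)^n\sigma^2M^{2d}\le\Theta(R)$. Since $s_n=0$ and $r_n=R$, this proves the theorem. \qed

\section{Comparison and continuity of Lyapunov exponents}

We first choose $\delta$ and $\ell_0$ and prove the lower bound in \eqref{main}. The constant $\ell_0$ is taken large enough for finitely many requirements, which appear in Lemma \ref{msa}, Proposition \ref{propFM} and the proof of Theorem \ref{thm2}. None of these requirements involves Theorem \ref{thm4}. Put $q=50d$.

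\begin{lemma}\label{msa}
The constants $\delta$ and $\ell_0$ can be chosen so that the following holds. If $N<\infty$, there is an integer $L$ with $N\le L\le\min\{N(\ln N)^C,N^2\}$ such that
\begin{equation}\label{scaleL}
\PP\Big(\max_{u\in B_L}\Phi_L(u,E)>L^{-q}\Big)\le L^{-q}.
\end{equation}
\end{lemma}

\begin{proof}
All Green functions in this proof are taken at the real energy $E$, so their moduli are symmetric in the two sites. Let
\[
P(\ell,t)=\PP\Big(\max_{u\in B_\ell}\Phi_\ell(u)>e^{-t}\Big).
\]
Let $Y\ge20$ be an even integer, $\ell\ge Y$ and $\ell'=Y\ell$. We claim that, for $t\ge0$ and a constant $C_1\ge1$ not depending on $Y$,
\begin{equation}\label{step}
P\big(\ell',\,Yt/2-C_1\ln\ell'\big)\le C_1Y^{2d}P(\ell,t)^2+(\ell')^{-4q}.
\end{equation}

Call a site $u$ bad if $\Phi_\ell(u)>e^{-t}$. Cover $\Lambda=B_{4\ell'}$ by $CY^d$ translates of $B_\ell$. Whether $w+B_\ell$ contains a bad site depends only on the potential in $w+B_{2\ell}$. So, outside an event of probability $CY^{2d}P(\ell,t)^2$, any two bad sites in $\Lambda$ are within distance $6\ell$. By Theorem A, outside a further event of probability $(\ell')^{-4q}$, all entries of $G_\Lambda$ and of $G_{u+B_{\ell'}}$, $u\in B_{\ell'}$, are at most $(\ell')^C$ in modulus.

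Work outside these two events. Let $u\in B_{\ell'}$ and $\ell'\le|v-u|\le\ell'+1$. As long as the two sites are more than $6\ell$ apart, one of them is not bad. By \eqref{R1} we can move that site a distance $\ell+1$, so that the old value of $|G_\Lambda|$ is at most $e^{-t}$ times the new one. We can make $Y/2$ such moves, because $(Y/2-1)(\ell+1)<\ell'-6\ell$, and all the cubes involved stay in $\Lambda$. Hence
\[
|G_\Lambda(u,v)|\le(\ell')^Ce^{-Yt/2},
\]
and \eqref{Phi} gives \eqref{step}.

Fix $Y\ge4C_1+4$. If $t\ge\ln\ell$, then $Yt/2-C_1\ln\ell'\ge2t\ge\ln\ell'$. Set
\[
\delta=\frac1{4C_1Y^{2d}},\qquad P_k=C_1Y^{2d}P(Y^kN,\,2^k\ln N).
\]
Then $P_0\le1/4$ by \eqref{crit}. For $\ell_0$ large, \eqref{step} gives $P_{k+1}\le P_k^2+N^{-2q}/4$. By induction,
\[
P_k\le\tfrac12\max\{2^{-2^k},N^{-2q}\}.
\]
Take the least $k$ with $2^k\ge2q\log_2N$, and put $L=Y^kN$. Then $L\le N(\ln N)^C$, which is at most $N^2$ for $\ell_0$ large, and \eqref{scaleL} follows.
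\end{proof}

\begin{proposition}\label{propFM}
Assume $N<\infty$, and let $L$ be given by Lemma \ref{msa}. If $\im z>0$ and $|z-E|\le(N-1)^{-A}$, then for all $y\in\Z^d$,
\begin{equation}\label{FM}
\EE|G(0,y;z)|^{1/8}\le C\,2^{-|y|/(L+2)} .
\end{equation}
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_L(0,z)$. Apply Lemma \ref{stab} to $B_L$ with $t=L^{q+3d}$. This is allowed because $t|B_L|\le CN^{108d}$. With \eqref{scaleL} it gives $\PP(\Phi>2L^{-q})\le CL^{-q}$. Theorem A gives $\EE\Phi^{1/2}\le CL^d$. By H\"older's inequality,
\begin{equation}\label{Phimom}
\EE\,\Phi^{3/8}\le CL^{d-q/4}.
\end{equation}

Let $|y|>L+2$ and $B=B_{L+1}$. Let $V'$ be obtained from $V$ by resampling the values in $B$ independently, and let $G'$ be its Green function. Put
\[
S=\max_{w\in B_{L+2}}|G'(w,y)| .
\]
For $b'\in B$,
\[
G(b',y)=G'(b',y)+\sum_{u\in B}G(b',u)\big(V'(u)-V(u)\big)G'(u,y).
\]
The equation for $G'$ at a site $u\in B$ gives $|V'(u)G'(u,y)|\le CS$. Combining this with \eqref{R1} for $Q=B_L$, we get
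\[
|G(0,y)|\le S\,\Phi\,\Xi,\qquad
\Xi=1+C\sum_{b',u\in B}|G(b',u)|\,(1+|V(u)|).
\]

Condition on $V'$. This fixes $S$ and the values of $V$ off $B$, while the values of $V$ in $B$ keep their original law. By Theorem A and the Cauchy--Schwarz inequality, $\EE[\Xi^{3/16}\mid V']\le CL^{2d}$. By H\"older's inequality and \eqref{Phimom},
\[
\EE\big[(\Phi\,\Xi)^{1/8}\,\big|\,V'\big]\le CL^{2d+(d-q/4)/3}.
\]
Let $f(y)=\EE|G(0,y)|^{1/8}$. Since $\EE S^{1/8}\le CL^d\max_{|w|\le L+2}f(y-w)$, and $3d+(d-q/4)/3<0$, we obtain for $\ell_0$ large
\[
f(y)\le\tfrac12\max_{|w|\le L+2}f(y-w),\qquad |y|>L+2 .
\]
Iterating this and using $f\le C$ proves \eqref{FM}.
\end{proof}

Theorem \ref{thm4} concerns energies with a polynomially small imaginary part. The next proposition lets the imaginary part tend to zero.

\begin{proposition}\label{propUB}
If $N<\infty$, then $\alpha_F(E+i\eta)\le\Theta(N)/N$ for all $0<\eta\le(N-1)^{-A}$.
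\end{proposition}

\begin{proof}
By \eqref{L2} and \eqref{inf} we have $\alpha_F(E+i\eta)\le C$, so we may assume that $N$ is large. Put
\[
R=N-1,\qquad x=Re_1,\qquad \Lambda=B_{N^2},\qquad z=E+i\eta,\qquad z_1=E+iR^{-A}.
\]
Let $\zeta$ be $z$ or $z_1$. By \eqref{R2}, \eqref{FM}, Theorem A and the Cauchy--Schwarz inequality,
\[
\EE|G(0,x;\zeta)-G_\Lambda(0,x;\zeta)|^{1/16}\le CN^{2d}\,2^{-N^2/(2L+4)} .
\]
Recall that $L\le N(\ln N)^C$. We use Markov's inequality here, Lemma \ref{stab} with $t=N^{6d+2}$, and Theorem \ref{thm4}. They show that, with probability at least $1-CN^{-2}$, the following three bounds hold:
\begin{gather*}
|G(0,x;\zeta)-G_\Lambda(0,x;\zeta)|\le e^{-\sqrt N}\quad\text{for }\zeta=z,z_1,\\
|G_\Lambda(0,x;z)|\ge\tfrac13|G_\Lambda(0,x;z_1)|,\qquad |G(0,x;z_1)|\ge e^{-\Theta(R)} .
\end{gather*}
Since $\Theta(R)=o(\sqrt N)$, they imply $|G(0,x;z)|\ge\frac14e^{-\Theta(R)}$. On the exceptional event we use \eqref{L2} and the Cauchy--Schwarz inequality. Thus $\EE\,a(0,x,z)\le\Theta(R)+C$, and \eqref{inf} with $n=R$ completes the proof.
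\end{proof}

\textbf{Proof of Theorem \ref{thm1}.}

Case $N=\infty$. For small $\eta$ let $R=\lfloor\eta^{-1/A}\rfloor$, so that $R^{-2A}\le\eta\le R^{-A}$. Theorem \ref{thm4} and \eqref{L2} give $\EE\,a(0,Re_1,E+i\eta)\le\Theta(R)+C$. By \eqref{inf}, $\alpha_F(E+i\eta)\le(\Theta(R)+C)/R$, which tends to $0$ with $\eta$. Hence $\alpha_F(E)=\beta_F(E)=0$.

Case $N<\infty$. Proposition \ref{propFM} gives $\beta_F(E)\ge c/L\ge1/(N\Theta(N))$. Proposition \ref{propUB} gives the upper bound in \eqref{main}. That bound implies $\alpha_F(E)\le CN^{-1/2}$, so
\begin{equation}\label{lnN}
\ln(2+N)\le C\ln\big(2+1/\alpha_F(E)\big)\le C\ln\big(2+1/\beta_F(E)\big).
\end{equation}
The last statement of the theorem follows from \eqref{main} and \eqref{lnN}. \qed

\textbf{Proof of Theorem \ref{thm2}.}
We may assume that $N=N_F(E)$ is finite. Let $L$ be given by Lemma \ref{msa}, and consider the event
\[
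\Big\{\max_{u\in B_L}\Phi_L(u)>1/L\Big\}.
\]
For $(F,E)$ its probability is at most $L^{-q}$, which is at most $\delta/2$ for $\ell_0$ large. By Theorem \ref{thm1}, $N_{F_c}(E_c)=\infty$, so for $(F_c,E_c)$ its probability exceeds $\delta$.

The event depends only on the $n=(4L+1)^d$ variables $V(x)-E$, $x\in B_{2L}$ (respectively $V(x)-E_c$). The total variation distance between the two product laws is at most
\[
\sqrt{2\big(1-(1-\rho^2)^n\big)}\le\sqrt{2n}\,\rho .
\]
Hence $L\ge c\rho^{-2/d}$. Since $N\le L\le N(\ln N)^C$, Theorem \ref{thm1} gives $\alpha_F(E)\le\Theta(L)/L$. The function $t\mapsto\Theta(t)/t$ is decreasing up to a constant factor, and the result follows. \qed

\textbf{Proof of Theorem \ref{thm3}.}

\emph{Step 1: boundary values.} Each $G(x,x;\cdot)$ is a Herglotz function, and each $G(x,y;\cdot)$ is a linear combination of Herglotz functions. By Fubini's theorem, the following holds for almost every $E$: almost surely all the limits $G(x,y;E+i0)$ exist and are finite, and $G(x,x;E+i0)\ne0$ for all $x$. For these $E$, the bounds of Lemmas \ref{tri} and \ref{nb} and the unconditional form of Theorem A pass to the limit. As in \eqref{inf}, we may define
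\[
\gamma(E)=\lim_{n\to\infty}\frac{\EE\,a(0,ne_1,E+i0)}n=\inf_{n\ge1}\frac{\EE\,a(0,ne_1,E+i0)+C_0}n ,
\]
a bounded non-negative function on $[-K,K]$. We claim that $\gamma\le\alpha_F$ almost everywhere.

Let $P_\eta$ be the Poisson kernel and $0<\eta'<\eta$. The function $\ln|G(0,x;\cdot)|$ is subharmonic and bounded above on $\{\im z\ge\eta'\}$. Hence
\[
\EE\,a(0,x,E_0+i\eta)+C_0\ge\int P_{\eta-\eta'}(E-E_0)\,\big(\EE\,a(0,x,E+i\eta')+C_0\big)\,dE .
\]
The integrand is non-negative, and the negative parts of $a$ are uniformly integrable by Theorem A. Let $\eta'\downarrow0$ and use Fatou's lemma. Then take $x=ne_1$, divide by $n$ and let $n\to\infty$. This gives
\[
\alpha_F(E_0+i\eta)\ge\int_{-K}^KP_\eta(E-E_0)\gamma(E)\,dE .
\]
Letting $\eta\downarrow0$ proves the claim at every Lebesgue point $E_0$ of $\gamma$.

\emph{Step 2: decay at a fixed energy.} Fix $E$ as in Step 1 with $\gamma(E)\le\alpha_F(E)$, and write $a(x,y)=a(x,y,E+i0)$. Let $Z=\liminf_na(0,ne_1)/n$. By Lemma \ref{tri} and the Borel--Cantelli lemma, almost surely
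\[
a(0,(n+1)e_1)\le a(0,e_1)+a(e_1,(n+1)e_1)+o(n).
\]
So $Z$ is at most its own shift by $e_1$. The shift is measure preserving and ergodic, so $Z$ is almost surely constant. Fatou's lemma gives $Z\le\gamma(E)\le\alpha_F(E)$.

For a site $o$, put $\mu(o)=\liminf_{|x|\to\infty}a(o,x)/|x|$. By translation invariance, $\mu(o)\le\alpha_F(E)$ almost surely. Theorem A and the Borel--Cantelli lemma give $\mu(o)\ge0$. If $N<\infty$, then \eqref{FM} holds at $E+i0$ by Fatou's lemma, and the Borel--Cantelli lemma gives $\mu(o)\ge c/L$. Using \eqref{main} and \eqref{lnN}, we conclude that almost surely
\begin{equation}\label{mu}
\frac{\alpha_F(E)}{\Theta(1/\alpha_F(E))}\le\mu(o)\le\alpha_F(E)\qquad\text{for all }o\in\Z^d .
\end{equation}

\emph{Step 3: spectral averaging.} We follow the method of Simon and Wolff \cite{SW}. Fix $o$ and write $V=(t,\omega)$, where $t=V(o)$. Let $\mathcal S(t,\omega)$ be the set of $E\in[-K,K]$ for which either \eqref{mu} or the properties of the boundary values in Step 1 fail for this potential. By Fubini's theorem, $\mathcal S(t_0,\omega)$ has Lebesgue measure zero for almost every $(t_0,\omega)$.

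Let $\lambda_{t,\omega}$ be the spectral measure of $H$ in the vector $\delta_o$. For every Borel set $\mathcal S$, the integral $\int\lambda_{t,\omega}(\mathcal S)\,dt$ equals the Lebesgue measure of $\mathcal S$ \cite{SW}. Since $F$ has a density, for almost every $(t,\omega)$ there is $t_0$ with $\lambda_{t,\omega}(\mathcal S(t_0,\omega))=0$.

Take such a potential $(t,\omega)$. Let $E\in[-K,K]$ be an eigenvalue whose eigenprojection $\Pi$ satisfies $\Pi(o,o)>0$. Then $E\notin\mathcal S(t_0,\omega)$. We have $\Pi(o,x)=\lim_{\eta\downarrow0}(-i\eta)G(o,x;E+i\eta)$, and by the rank-one formula the ratio $G(o,x;z)/G(o,o;z)$ does not depend on $V(o)$. Therefore
\[
\frac{\Pi(o,x)}{\Pi(o,o)}=\frac{G_{(t_0,\omega)}(o,x;E+i0)}{G_{(t_0,\omega)}(o,o;E+i0)} .
\]
Since $|(\Pi\delta_o)(x)|=|\Pi(o,x)|$, the decay rate $m(\Pi\delta_o)$ satisfies the bounds in \eqref{mu}.

It remains to see that $E$ is simple. Otherwise some eigenfunction vanishes at $o$, and it is then also an eigenfunction for the potential $(t_0,\omega)$. This makes some $G_{(t_0,\omega)}(x,x;E+i\eta)$ diverge as $\eta\downarrow0$, which contradicts $E\notin\mathcal S(t_0,\omega)$. So every eigenfunction with eigenvalue $E$ is a multiple of $\Pi\delta_o$. Each eigenvalue has $\Pi(o,o)>0$ for some $o$, and there are countably many sites. This proves the theorem. \qed

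\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. M. Graf. Localization bounds for an electron gas. \emph{J. Phys. A} 31 (1998).

\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993).

\bibitem{ASFH} M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark. Finite-volume fractional-moment criteria for Anderson localization. \emph{Comm. Math. Phys.} 224 (2001).

\bibitem{AW} M. Aizenman and S. Warzel. \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}. American Mathematical Society, 2015.

\bibitem{AGH} R. Arratia, S. Garibaldi and A. W. Hales. The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. \emph{Bernoulli} 24 (2018).

\bibitem{BES} J. Bellissard, A. van Elst and H. Schulz-Baldes. The noncommutative geometry of the quantum Hall effect. \emph{J. Math. Phys.} 35 (1994).

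\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{CCFS} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer. Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.} 57 (1986).

\bibitem{Cha} L. Chayes. On the critical behavior of the first passage time in $d\ge3$. \emph{Helv. Phys. Acta} 64 (1991).

\bibitem{DLW} M. Damron, W.-K. Lam and X. Wang. Asymptotics for 2D critical first passage percolation. \emph{Ann. Probab.} 45 (2017).

\bibitem{DK} H. von Dreifus and A. Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124 (1989).

\bibitem{Fis} D. S. Fisher. Critical behavior of random transverse-field Ising spin chains. \emph{Phys. Rev. B} 51 (1995).

\bibitem{Flu} M. Flury. Large deviations and phase transition for random walks in random nonnegative potentials. \emph{Stochastic Process. Appl.} 117 (2007).

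\bibitem{GM} I. Garc\'ia-Mata, J. Martin, R. Dubertrand, O. Giraud, B. Georgeot and G. Lemari\'e. Two critical localization lengths in the Anderson transition on random graphs. \emph{Phys. Rev. Research} 2 (2020).

\bibitem{GK} F. Germinet and A. Klein. Bootstrap multiscale analysis and localization in random media. \emph{Comm. Math. Phys.} 222 (2001).

\bibitem{GS} I. Goldsheid and S. Sodin. Lower bounds on Anderson-localised eigenfunctions on a strip. arXiv:2012.03017.

\bibitem{Har} A. B. Harris. Effect of random defects on the critical behaviour of Ising models. \emph{J. Phys. C} 7 (1974).

\bibitem{KMZ} E. Kosygina,T. S. Mountford and M. P. W. Zerner. Lyapunov exponents of Green's functions for random potentials tending to zero. \emph{Probab. Theory Related Fields} 150 (2011).

\bibitem{Le} T. T. H. Le. On the continuity of Lyapunov exponents of random walks in random potentials. arXiv:1306.5152.

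\bibitem{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, September 2026, github.com/openai/math.

\bibitem{PSZ} F. P\'azm\'andi, R. T. Scalettar and G. T. Zim\'anyi. Revisiting the theory of finite size scaling in disordered systems: $\nu$ can be less than $2/d$. \emph{Phys. Rev. Lett.} 79 (1997).

\bibitem{Rei} D. Reimer. Proof of the van den Berg--Kesten conjecture. \emph{Combin. Probab. Comput.} 9 (2000).

\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} 39 (1986).

\bibitem{Zer} M. P. W. Zerner. Directional decay of the Green's function for a random nonnegative potential on $\Z^d$. \emph{Ann. Appl. Probab.} 8 (1998).

\bibitem{Zyg} N. Zygouras. Lyapounov norms for random walks in low disorder and dimension greater than three. \emph{Probab. Theory Related Fields} 143 (2009).

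\end{thebibliography}

\end{document}
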